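# Large deviations for random convex hulls and the second Painlevé equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calka, Schreiber and Yukich [*Ann. Probab.* **41** (2013) 50–108] describe the Gaussian fluctuations of random polytopes in the ball by means of a parabolic scaling limit. This paper determines the large deviations. For every convex body in $\mathbb R^d$ of positive affine surface area, with no smoothness assumption, we prove a joint large deviation principle for the vertex count and the missed volume, for both Poisson and binomial input. The rate function depends on the body only through its affine surface area, and it is built from one universal function of one variable. In the plane we find this function exactly: it is given by the first real pole of a distinguished solution of the second Painlevé equation. Finally, for the ball in dimension $d\ge4$, we show that the upper tails of all other face numbers decay at slower speeds, which we identify.

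## 1. Introduction

Fix $d\ge2$ and a convex body $K\subset\mathbb R^d$. Write $K_\lambda$ for the convex hull of a Poisson point process $\mathcal P_\lambda$ of intensity $\lambda$ in $K$, and $f_k(K_\lambda)$ for its number of $k$-faces. Our main functionals are
$$N_\lambda:=f_0(K_\lambda),\qquad V_\lambda:=\lambda\operatorname{Vol}(K\setminus K_\lambda).$$
Put $\tau:=(d-1)/(d+1)$. Let $\Omega_K(dx):=\kappa(x)^{1/(d+1)}\mathcal H^{d-1}(dx)$ on $\partial K$, where $\kappa$ is the generalized Gauss curvature. The total mass $\Omega(K)$ is the affine surface area.

The typical behavior of these functionals has been studied since Rényi and Sulanke [18]. By a theorem of Schütt [19], both means equal $(c_d\Omega(K)+o(1))\lambda^\tau$. Central limit theorems for smooth bodies go back to Groeneboom [12] and Reitzner [17]. Variance asymptotics in all dimensions are due to Calka, Schreiber and Yukich [6] for the ball, and to Calka and Yukich [7] for smooth bodies.

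Less is known about deviations of the order of the mean. Vu [21] and Calka and Schreiber [5] bound their probabilities by stretched exponentials with exponents smaller than $\tau$. Grote and Thäle [14] prove concentration inequalities and moderate deviation principles. Brunel [3] bounds the upper tail of the missed volume beyond a large multiple of $\lambda^\tau$. To our knowledge, no large deviation principle for $N_\lambda$ or $V_\lambda$ was known, even in the disk. We prove the following.

- **Exponential moments** (Theorem 4.1). There is a convex function $G:\mathbb R\to\mathbb R$, depending only on $d$, such that for every $K$, $s\in\mathbb R$ and $t<1$,
$$\lim_{\lambda\to\infty}\lambda^{-\tau}\log\mathbb E e^{sN_\lambda+tV_\lambda}=\Omega(K)\Lambda(s,t),\qquad \Lambda(s,t):=(1-t)^\tau G\big(s-\log(1-t)\big).\tag{1.1}$$
Differentiation at the origin recovers Schütt's theorem.

- **A large deviation principle** (Theorem 5.1). If $\Omega(K)>0$, then $(N_\lambda,V_\lambda)/(\Omega(K)\lambda^\tau)$ satisfies the full large deviation principle with speed $\Omega(K)\lambda^\tau$. Its rate function is the Legendre transform of $\Lambda$. The same holds for a fixed number of uniform points.

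- **An exact solution in the plane** (Theorem 6.1). For $\alpha>0$, let $q_\alpha$ be the unique solution of
$$q''=2q^3+yq+\alpha,\qquad q(y)=O(1/|y|)\quad\text{as }y\to-\infty,\tag{1.2}$$
and let $y_\alpha$ be its smallest real pole. For $d=2$,
$$G\Big(\log\frac{\alpha(\alpha+1)}2\Big)=-4^{-1/3}\,y_\alpha.\tag{1.3}$$
For example, $\log\mathbb E\,3^{N_\lambda}=(\Omega(K)+o(1))\lambda^{1/3}$ in every planar convex body. Explicit constants were previously known for the mean [18] and the variance [10]. For convex chains in a triangle, Buchta [4] found the exact distribution.

- **A change of speed from dimension four on** (Theorem 7.1). For $d\le3$, Euler's relation expresses all face numbers through $N_\lambda$. For the ball with $d\ge4$ and $k\ge1$, the upper tail of $f_k(K_\lambda)$ has speed $\lambda^{\tau/\nu}\log\lambda$, where $\nu=\min(k+1,\lfloor d/2\rfloor)$.

We do not obtain a formula for $G$ when $d\ge3$, nor the constant in the last result.

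The parabolic scaling below is that of [6], and the use of almost everywhere second differentiability follows [19]. Approximation by independent blocks is a standard route to large deviations; see [20]. It does not apply directly to $V_\lambda$, since one empty cap can increase $V_\lambda$ by $\lambda^\tau$ at a cost of only $e^{-\lambda^\tau}$. We therefore approximate the vertex count alone, with variable intensity, and recover the volume from an exact identity.

## 2. Basic functionals and their exponential moments

Put $m:=d-1$, so that $\tau=m/(m+2)$. We write $|\cdot|$ for Lebesgue measure. Positive constants $c,C$ may change from line to line and never depend on $\lambda$.

Let $b$ be a Borel function on $K$, bounded above and away from zero. Under $\mathbb E^b$, the process $\mathcal P_\lambda$ has intensity $\lambda b(x)\,dx$. Let $\mu_\lambda$ be the counting measure of the vertices of $K_\lambda$.

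**Lemma 2.1.** *Let $s,t$ be bounded Borel functions with $\sup t<1$, and put $b:=1-t$. Then*
$$\mathbb E\exp\Big(\langle s,\mu_\lambda\rangle+\lambda\int_{K\setminus K_\lambda}t\,dx\Big)=\mathbb E^b\exp\langle s-\log b,\mu_\lambda\rangle .$$

*Proof.* By the Mecke formula, the vertex set has density
$$\frac1{k!}\prod_{i=1}^k\lambda b(x_i)\,\exp\Big(-\lambda\int_{K\setminus\operatorname{conv}(x_1,\dots,x_k)}b\,dx\Big)\tag{2.1}$$
on $k$-tuples in convex position. Compare this with the case $b=1$. ∎

Identities of this kind, with constant $s$ and $t$, appear in Beermann and Reitzner [2].

Bárány [1] showed that $k$ uniform points in a cube are in convex position with probability at most $(Ck^{-2/m})^k$. We use this as follows.

**Lemma 2.2.** *Consider a Poisson process of intensity at most $\rho$ in a convex body $D$. Let $M_D$ be the largest size of a subset in convex position. With $C=C(d)$, for $k\ge1$ and $a\ge0$,*
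$$P[M_D\ge k]\le\big(C\rho|D|k^{-1/\tau}\big)^k,\qquad \log\mathbb E e^{aM_D}\le C(e^a\rho|D|)^\tau .$$

*Proof.* Enclose $D$ in a parallelotope of volume at most $C|D|$. The first bound follows by taking the expected number of $k$-subsets in convex position, since $1+2/m=1/\tau$. With $y:=Ce^a\rho|D|$, it gives
$$\mathbb E e^{aM_D}\le\sum_{k\ge0}(y^{\tau k}/k!)^{1/\tau}\le\exp(y^\tau/\tau).\qquad∎$$

In particular $\log\mathbb E^be^{aN_\lambda}=O(\lambda^\tau)$ for each $a\geq 0$.

Call an event *overwhelming* if its probability is at least $1-Ce^{-c\lambda}$. For compact $S\subset\operatorname{int}K$, the event $\{S\subset\operatorname{int}K_\lambda\}$ is overwhelming, since it holds once finitely many suitable fixed balls are occupied.

**Lemma 2.3.** *Let $X,X'$ and $Y\ge0$ be random variables depending on $\lambda$. Suppose that $|X|,|X'|\le aN_\lambda$, and that $|X-X'|\le aY$ on an overwhelming event. For $0<\varepsilon<1/2$,*
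$$\limsup_{\lambda\to\infty}\lambda^{-\tau}\big|\log\mathbb E^be^X-\log\mathbb E^be^{X'}\big|\le C\varepsilon+\limsup_{\lambda\to\infty}\lambda^{-\tau}\log\mathbb E^be^{aY/\varepsilon},$$
*where $C$ depends only on $a$, $b$ and $K$.*

*Proof.* Hölder's inequality gives
$$\log\mathbb E^be^X\le(1-2\varepsilon)\log\mathbb E^be^{X'}+\varepsilon\log\mathbb E^be^{2X'}+\varepsilon\log\mathbb E^be^{|X-X'|/\varepsilon}.$$
The first two logarithms on the right are $O(\lambda^\tau)$ in absolute value, by Lemma 2.2 and Jensen's inequality. By Cauchy–Schwarz, the last expectation is at most $\mathbb E^be^{aY/\varepsilon}+o(1)$. Now exchange $X$ and $X'$. ∎

We also use Hölder's inequality in the following form. If the variables $Y_i$ split into $H$ classes, each consisting of independent variables, then
$$\log\mathbb E\exp\sum_iY_i\le\frac1H\sum_i\log\mathbb E e^{HY_i}.\tag{2.2}$$

*Plan of the paper.* Section 3 bounds the vertex count in a block from above and below by local functionals. Section 4 assembles the blocks and proves (1.1) for variable $s$ and $t$. Section 5 deduces the large deviation principle. Section 6 solves the planar case, and Section 7 treats the other face numbers.

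## 3. Hull processes in a block

Write points of $\mathbb R^d$ as $(v,h)\in\mathbb R^m\times\mathbb R$. Let $Q\subset\mathbb R^m$ be a parallelotope, $3Q$ its concentric dilate, and $f$ a continuous convex function on $3Q$. Consider a Poisson process on $\{v\in3Q,\ h\ge f(v)\}$ with intensity between $\rho/B$ and $B\rho$.

A point of the process lying over $Q$ is an *outer vertex* if the graph of some affine function $\ell$ passes through it and lies strictly below all other points. It is an *inner vertex* if $\ell$ can be chosen so that also $\ell<f$ on $\partial Q$. Let $N^+(Q)\ge N^-(Q)$ be the numbers of outer and inner vertices.

For an inner vertex, convexity gives $\ell<f$ everywhere outside $Q$. Hence the inner vertices lie in, and are determined by the process in, the set
$$Z_Q:=\{(v,h):v\in Q,\ f(v)\le h\le\max_Qf\}.$$
Let $\omega(Q)$ be the least $\omega$ such that $0\le f-\ell_0\le\omega$ on $3Q$ for some affine $\ell_0$.

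**Lemma 3.1.** *For $a\ge0$ there is $C=C(a,B,d)$ such that*
$$\log\mathbb E e^{aN^+(Q)}\le C\big(1+\rho|Q|\omega(Q)\big)^\tau.$$

*Proof.* After an affine map, $Q$ is a unit cube, $\rho=1$ and $0\le f\le\omega$. Let $T\ge\omega$ be the least height such that each of the $2^m$ unit corner cubes of $3Q$ carries a point of height at most $T$. Then $P[T\ge\omega+j]\le2^me^{-j/B}$.

The convex hull of the projections of these $2^m$ points contains $Q$. Thus all outer vertices lie in $Q\times[0,T]$, and they are in convex position. Cauchy–Schwarz and Lemma 2.2 give
$$\mathbb E e^{aN^+(Q)}\le C\sum_{j\ge0}e^{-j/(2B)}e^{C(\omega+j+1)^\tau}\le e^{C(1+\omega)^\tau}.\qquad∎$$

Now take unit intensity, $Q=[0,R]^m$ and $f(v)=\frac12\langle Av,v\rangle$, with $A$ positive semidefinite. For $A=\mathrm{Id}$ this is, up to a change of coordinates, a block of the paraboloid hull process of [6]. Define
$$g_R(A,s):=R^{-m}\log\mathbb E e^{sN^-(Q)},\qquad e_R(A,a):=R^{-m}\log\mathbb E e^{a(N^+(Q)-N^-(Q))}.$$

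**Lemma 3.2.** *For $R\ge1$, bounded $s$ and bounded $a\ge0$,*
$$|g_R(A,s)|+e_R(A,a)\le C(1+\operatorname{tr}A)^\tau.$$
*For fixed $A$ and $a$, we have $e_R(A,a)\to0$ as $R\to\infty$.*

*Proof.* The bound follows from Lemma 3.1, because $\omega(Q)\le CR^2\operatorname{tr}A$.

Consider cells $Q'$ of a lattice tiling with $3Q'\subset3Q$. An outer vertex of $Q$ lying over $Q'$ is an outer vertex of $Q'$. By (2.2) with $H=3^m$, any family of such cells satisfies
$$\log\mathbb E\exp\Big(a\sum N^+(Q')\Big)\le C\sum\big(1+|Q'|\omega(Q')\big)^\tau.\tag{3.1}$$

Fix a small $\delta>0$. If $A$ is singular, cover $Q$ by $C\delta^{1-m}$ boxes with side $R/4$ along a null vector of $A$ and all other sides $\delta R$. Then $|Q'|\omega(Q')\le C\delta^{m+1}R^{m+2}$, and (3.1) gives $\limsup_R e_R\le C\delta^{2/(m+2)}$.

Suppose that $A$ is positive definite. Cover the part of $Q$ within $\delta R$ of $\partial Q$ by $C\delta^{1-m}$ cubes of side $\delta R$. For these cubes the right side of (3.1) is at most $C\delta R^m+C_\delta$.

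Let $(v,h)$ be any other outer vertex, with affine function $\ell$, and suppose that it is not inner. Then $\ell\ge f$ at $v$ and at some $v'\in\partial Q$. Hence $\ell-f\ge c_\delta R^2$ at the midpoint of $v$ and $v'$. Since $\ell-f$ has Hessian $-A$, a bound of the same form holds on a half-ball of radius $c_\delta R$ about this midpoint. So one of $C_\delta$ fixed sets of volume $c_\delta R^{m+2}$ is empty.

This event has probability at most $C_\delta\exp(-c_\delta R^{m+2})$. By Cauchy–Schwarz and Lemma 3.1, it contributes $o(1)$ to the expectation defining $e_R$. Thus $\limsup_R e_R\le C\delta$. In both cases, let $\delta\to0$. ∎

## 4. Exponential asymptotics for empirical measures

Call a bounded Borel function on $K$ *regular* if it is continuous at $\mathcal H^m$-almost every point of $\partial K$.

**Theorem 4.1.** *There is a convex function $G:\mathbb R\to\mathbb R$, depending only on $d$, with the following property. For every convex body $K$ and all regular $s,t$ with $\sup t<1$,*
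$$\lim_{\lambda\to\infty}\lambda^{-\tau}\log\mathbb E\exp\Big(\langle s,\mu_\lambda\rangle+\lambda\int_{K\setminus K_\lambda}t\,dx\Big)=\int_{\partial K}\Lambda(s(x),t(x))\,\Omega_K(dx),$$
*with $\Lambda$ as in (1.1). Moreover $G(0)=0$, and $c_d:=G'(0)$ exists and is positive.*

*Proof.* By Lemma 2.1, the limit formula reduces to showing that, for regular $s$ and $b$ with $\inf b>0$,
$$\lim_{\lambda\to\infty}\lambda^{-\tau}\log\mathbb E^be^{X}=\int_{\partial K}b^\tau G(s)\,d\Omega_K,\qquad X:=\langle s,\mu_\lambda\rangle.\tag{4.1}$$

*Charts.* A chart is an open set $U$, with orthonormal coordinates $(v,h)$, such that $\mathcal H^m(\partial U\cap\partial K)=0$ and some upward translate of $\overline{K\cap U}$ lies in $\operatorname{int}K$. Then $\partial K\cap U$ lies on the graph of the convex function describing the lower boundary of $K$. A suitable small ball about any boundary point is a chart.

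Cover $\partial K$ by charts $U_1,\dots,U_J$, with lower boundary functions $f_1,\dots,f_J$. Put
$$K^i:=(K\cap U_i)\setminus\bigcup_{j<i}U_j,\qquad \Gamma_i:=\{v:(v,f_i(v))\in K^i\}.$$
Let $\mathcal E$ be the overwhelming event that $\operatorname{int}K_\lambda$ contains $K\setminus\bigcup_iU_i$ and a fixed small neighborhood of each of the upward translates.

*Blocks.* Fix $R\ge1$ and put $r:=R\lambda^{-1/(m+2)}$. In chart $i$, choose a compact convex set that contains the projection of $K^i$ and lies in the interior of the projection of $K$. Consider the cubes $Q$ of a grid of mesh $r$ that meet this set. To apply Section 3, extend $\mathcal P_\lambda$ above $K$ by an independent Poisson process of intensity $\lambda$.

Call $Q$ *admissible* if $Z_Q\subset K^i$. For such $Q$ let $X_Q$ be the sum of $s$ over its inner vertices, and otherwise let $X_Q:=0$. Put
$$Y_Q:=\#\{\text{outer vertices of }Q\text{ in }K^i\}-N^-(Q)\mathbf 1\{Q\text{ admissible}\}\ge0 .$$
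Let $X'$ and $Y$ be the sums of the $X_Q$ and the $Y_Q$ over all cubes of all charts.

The $X_Q$ are independent, and inner vertices of admissible cubes are vertices of $K_\lambda$. Conversely, on $\mathcal E$ every vertex of $K_\lambda$ lies in some $K^i$, over some cube $Q$. A hyperplane exposing it must pass below the upward translate. For large $\lambda$, it therefore lies below all other points over $3Q$, including the added ones. So the vertex is an outer vertex of $Q$. Hence $|X-X'|\le\|s\|_\infty Y$ on $\mathcal E$.

*The limit $\lambda\to\infty$.* Work in chart $i$, write $f=f_i$, and let $Q(v)$ be the cube containing $v$. For any function $F$ of the cubes,
$$\lambda^{-\tau}\sum_QF(Q)=R^{-m}\int F(Q(v))\,dv.\tag{4.2}$$
We apply this to $F(Q)=\log\mathbb E^be^{X_Q}$ and to $F(Q)=\log\mathbb E^be^{aY_Q}$.

By Alexandrov's theorem, for almost every $v$ the function $f$ has a second order Taylor expansion at $v$, with Hessian $A$. We may also assume that $s$, $b$ and $\mathbf 1_{K^i}$ are continuous at $x:=(v,f(v))$. Translate $Q(v)$, subtract a suitable affine function from the heights, and scale space by $\lambda^{1/(m+2)}$ and height by $b(x)\lambda^{2/(m+2)}$. Then $Q(v)$ becomes $[0,R]^m$. The function $f$ converges uniformly to the quadratic form with Hessian $b(x)A$, and the intensity converges locally uniformly to $1$.

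We can thus couple the rescaled process with its limit so that, with probability tending to one, they agree below any fixed height. Their outer vertices then also agree with probability tending to one. Indeed, the corner points in the proof of Lemma 3.1 bound all relevant functions $\ell$ on $3Q$, so sufficiently high points play no role.

The inner vertices agree too, unless some outer vertex of the limit process has $\sup_\ell\min_{\partial Q}(f-\ell)=0$. Given the other points and the spatial coordinate, this holds for at most one height. By the Mecke formula it has probability zero.

Lemma 3.1 now gives convergence of the exponential moments. If $v\in\Gamma_i$, the two choices of $R^{-m}F(Q(v))$ tend to $g_R(b(x)A,s(x))$ and $e_R(b(x)A,a)$. Otherwise both tend to $0$.

To pass to the limit in (4.2), let $v_Q$ be the center of $Q$ and let $\mathbf e_j$ be the coordinate vectors. The cross-polytope with vertices $v_Q\pm2mr\mathbf e_j$ contains $3Q$. Subtracting a supporting affine function at $v_Q$, we get
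$$\omega(Q)\le\sum_{j=1}^m\big[f(v_Q+2mr\mathbf e_j)+f(v_Q-2mr\mathbf e_j)-2f(v_Q)\big].$$
These second differences telescope along grid lines, and $f$ is Lipschitz on the region considered. Therefore $\sum_Q\omega(Q)\le Cr^{2-m}$, that is,
$$\int\lambda r^m\omega(Q(v))\,dv\le CR^{m+2}.$$
By Lemma 3.1 the integrands in (4.2) are bounded in $L^{1/\tau}$, so they are uniformly integrable. Using (2.2) for $Y$, we obtain
$$\lim_{\lambda\to\infty}\lambda^{-\tau}\log\mathbb E^be^{X'}=\sum_i\int_{\Gamma_i}g_R(bD^2f_i,s)\,dv,\tag{4.3}$$
$$\limsup_{\lambda\to\infty}\lambda^{-\tau}\log\mathbb E^be^{aY}\le\sum_i\int_{\Gamma_i}e_R(bD^2f_i,3^mJa)\,dv.\tag{4.4}$$

*The limit $R\to\infty$.* The function $\operatorname{tr}D^2f_i$ is integrable on $\Gamma_i$. By Lemma 3.2 and dominated convergence, the right side of (4.4) tends to $0$. Apply Lemma 2.3, letting $R\to\infty$ and then $\varepsilon\to0$. It follows that both limits below exist and are equal:
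$$\lim_{\lambda\to\infty}\lambda^{-\tau}\log\mathbb E^be^{X}=\lim_{R\to\infty}\sum_i\int_{\Gamma_i}g_R(bD^2f_i,s)\,dv.\tag{4.5}$$

*Identification of the limit.* Let $D$ be an open parallelotope whose closure lies in the interior of a closed parallelotope $D'$. For large $T$, take
$$K=\{v\in D',\ \tfrac12\langle Av,v\rangle\le h\le4T\},\qquad U_1=D\times(-T,T).\tag{4.6}$$
Apply (4.5) with $b=1$ and test function $s\mathbf 1_{U_1}$, where $s\in\mathbb R$. This shows that $g(A,s):=\lim_Rg_R(A,s)$ exists, and that the left side of (4.5) equals $|D|g(A,s)$.

That left side is invariant under the volume preserving maps $(v,h)\mapsto(Sv,h/|\det S|)$. Thus
$$g(A,s)=|\det S|\,g(A',s),\qquad A':=|\det S|^{-1}S^{-\top}AS^{-1}.$$
If $A$ is positive definite, we can arrange that $A'=\mathrm{Id}$, and then $|\det S|=(\det A)^{1/(d+1)}$. If $A$ is singular, let $S$ act as $2$ on a null vector and as $2^{-1/d}$ on its orthogonal complement. Then $A'=A$ and $|\det S|\ne1$, so $g(A,s)=0$. In both cases
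$$g(A,s)=(\det A)^{1/(d+1)}G(s),\qquad G:=g(\mathrm{Id},\cdot).$$
The function $G$ is finite and convex, and $G(0)=0$. On the graph of $f_i$ we have $d\Omega_K=(\det D^2f_i)^{1/(d+1)}dv$. Dominated convergence in (4.5) proves (4.1).

*The derivative at zero.* Use (4.6) with $A=\mathrm{Id}$ and $|D|=1$, and write $g_R=g_R(\mathrm{Id},\cdot)$. For $s<0$ we have $X\le X'$, so $G(s)\le g_R(s)$. For $0<s\le1/2$, the Cauchy–Schwarz and Jensen inequalities give
$$G(s)\le\tfrac12g_R(2s)+s\eta_R,$$
where $\eta_R\to0$ is the right side of (4.4) for $a=1$. Hence
$$0<g_R'(0)\le G'(0-)\le G'(0+)\le g_R'(0)+\eta_R .$$
Let $R\to\infty$. ∎

## 5. Large deviation principles for the vertex count and the volume

For $\xi\in\mathbb R^2$ define
$$I(\xi):=\sup\{\langle\theta,\xi\rangle-\Lambda(\theta):\ \theta\in\mathbb R\times(-\infty,1)\}.$$

**Theorem 5.1.** *Let $K$ be a convex body with $\Omega(K)>0$. Put $a_\lambda:=\Omega(K)\lambda^\tau$ and $\Xi_\lambda:=(N_\lambda,V_\lambda)/a_\lambda$. For every Borel set $B\subset\mathbb R^2$,*
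$$-\inf_{\operatorname{int}B}I\le\liminf_{\lambda\to\infty}\frac{\log P[\Xi_\lambda\in B]}{a_\lambda}\le\limsup_{\lambda\to\infty}\frac{\log P[\Xi_\lambda\in B]}{a_\lambda}\le-\inf_{\overline B}I .$$
*The function $I$ is convex, has compact level sets, and vanishes only at $(c_d,c_d)$.*

*If $|K|=1$, the same bounds and (1.1) hold for the convex hull of $n$ independent uniform points, with $\lambda$ replaced by $n$.*

**Remarks.** (i) By the contraction principle, the rate function of the vertex count is the Legendre transform of $G$. That of the missed volume is the Legendre transform of $(1-t)^\tau G(-\log(1-t))$, $t<1$. Each of the two therefore determines the other.

(ii) For $b>0$, the function $\Lambda$ vanishes and is differentiable at $(\log b,1-b)$. Its gradient there is $\xi_b:=c_d(b^\tau,b^{\tau-1})$. Thus
$$I(\xi_b)=c_db^\tau\big(\log b+b^{-1}-1\big).\tag{5.1}$$
So both marginal rate functions are finite on $(0,\infty)$ and positive away from $c_d$. The speed $\lambda^\tau$ is the correct one for both tails of both functionals.

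(iii) We do not know that $G$ is differentiable everywhere when $d\ge3$, so the Gärtner–Ellis theorem does not give the full lower bound. The proof uses different tilts on different parts of $\partial K$.

*Proof of Theorem 5.1.* The function $\Lambda$ is finite near the origin. So (1.1) and the exponential Chebyshev inequality give exponential tightness, compact level sets and the upper bound; see [9, Section 2.3]. The zeros of $I$ form the subdifferential of $\Lambda$ at the origin, which is $\{(c_d,c_d)\}$.

*Lower bound.* Let $\mathcal D$ be the dense subset of $\{t<1\}$ on which the convex function $\Lambda$ is differentiable. Take $\theta_1,\dots,\theta_k\in\mathcal D$ and positive weights $p_j$ with sum one. Put $\zeta_j:=\nabla\Lambda(\theta_j)$.

Choose a direction that is not normal to any of the at most countably many facets of $K$. Hyperplanes orthogonal to it meet $\partial K$ in null sets. We can therefore cut $K$ into slabs $S_j$ with $\Omega_K(S_j)=p_j\Omega(K)$, and their indicators are regular. Let $\Xi^j$ be the contribution of $S_j$ to $\Xi_\lambda$. By Theorem 4.1,
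$$a_\lambda^{-1}\log\mathbb E\exp\Big(a_\lambda\sum_j\langle\theta_j',\Xi^j\rangle\Big)\to\sum_jp_j\Lambda(\theta'_j)$$
for all $\theta'_j$ in the half-plane $\{t<1\}$.

The limit is differentiable at $(\theta_j)_j$. Under the law tilted with these parameters, Chernoff's bound therefore gives $\Xi^j\to p_j\zeta_j$ in probability. Undoing the tilt, we find for every neighborhood $O$ of $\sum_jp_j\zeta_j$ that
$$\liminf_{\lambda\to\infty} a_\lambda^{-1}\log P[\Xi_\lambda\in O]\ge-\sum_jp_j\big(\langle\theta_j,\zeta_j\rangle-\Lambda(\theta_j)\big)=-\sum_jp_jI(\zeta_j).$$
Thus the lower bound holds with $I$ replaced by $\tilde I$, the lower semicontinuous convex hull of the restriction of $I$ to $\nabla\Lambda(\mathcal D)$.

It remains to show that $\tilde I=I$. The Legendre transform $\tilde I^*$ is at most $\Lambda$ on $\{t<1\}$ and equals $\Lambda$ on $\mathcal D$. By continuity the two agree on $\{t<1\}$. For $t>1$, (5.1) gives
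$$\tilde I^*(s,t)\ge c_db^\tau(s-\log b)+c_db^{\tau-1}(t-1+b)\to\infty\qquad(b\to0).$$
By convexity, the line $t=1$ does not affect the supremum defining $\tilde I^{**}$. Hence $\tilde I=\tilde I^{**}=I$.

*Binomial input.* The binomial sample is $\mathcal P_n$ conditioned on an event of probability at least $1/(e\sqrt n)$. This transfers the upper bound.

At a polytope with $k\le n$ vertices and missed volume $w$, the ratio of the binomial density to (2.1) is
$$\frac{n(n-1)\cdots(n-k+1)}{n^k}\,(1-w)^{n-k}e^{nw}.$$
When $k$ and $nw$ are $O(n^\tau)$, its logarithm is $O(n^{2\tau-1})=o(n^\tau)$. This transfers the lower bound. Finally, (1.1) follows from Varadhan's lemma [9, Theorem 4.3.1]. Its moment condition is supplied by the Poisson case at a slightly larger multiple of $(s,t)$. ∎

## 6. Exact results in the plane

In this section $d=2$. We use two classical facts about the equation $q''=2q^3+yq+\alpha$; see [13].

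- Every solution is meromorphic in $\mathbb C$. At each pole $y_0$ it has the form $\pm(y-y_0)^{-1}+O(y-y_0)$.
- Define the Yablonskii–Vorob'ev polynomials by $Q_0=1$, $Q_1=y$ and $Q_{j+1}Q_{j-1}=yQ_j^2-4(Q_jQ_j''-Q_j'^2)$. They have simple roots, and consecutive ones are coprime. For an integer $\alpha=j\ge1$, the function $Q_{j-1}'/Q_{j-1}-Q_j'/Q_j$ is a solution.

**Theorem 6.1.** *For every $\alpha>0$, problem (1.2) has exactly one solution $q_\alpha$. It has a smallest real pole $y_\alpha$, and*
$$G(s)=-4^{-1/3}y_\alpha,\qquad\alpha=\tfrac12\big(\sqrt{1+8e^s}-1\big).$$
*The function $G$ is real analytic on $\mathbb R$.*

**Remark.** For an integer $\alpha=j$, uniqueness shows that $q_j$ is the rational solution. Since $Q_2=y^3+4$ and $Q_3=y^6+20y^3-80$, we get
$$G(\log3)=1,\qquad G(\log6)=\Big(\frac{5+3\sqrt5}2\Big)^{1/3}.$$
By (1.1), every planar convex body then also satisfies $\lambda^{-1/3}\log\mathbb E e^{2V_\lambda/3}\to3^{-1/3}\Omega(K)$.

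By Theorem 4.1 we may compute $G$ in any convenient body. We choose the parabolic segments
$$S_\lambda:=\{(u,h):0\le u\le1,\ 0\le h\le6\lambda u(1-u)\},\qquad|S_\lambda|=\lambda.$$
Take a unit intensity Poisson process in $S_\lambda$ and add the two corners. Let $N^\circ_\lambda$ count the vertices of the convex hull other than the corners. Fix $z=e^s$ and put $\varphi(\lambda):=\mathbb E z^{N_\lambda^\circ}$.

**Lemma 6.1.** *We have $\lambda^{-1/3}\log\varphi(\lambda)\to12^{1/3}G(s)$ as $\lambda\to\infty$.*

*Proof.* We may equally use intensity $\lambda$ in $K=S_1$, for which $\Omega(K)=12^{1/3}$. Then $N^\circ_\lambda\le N_\lambda$.

Suppose that a vertex of $K_\lambda$ of height at least $\delta$ is lost when the corners are added. The closed outer half-plane of a line exposing it then contains a corner. So the midpoint of the vertex and that corner is not in $\operatorname{int}K_\lambda$. All such midpoints lie in a compact subset of $\operatorname{int}K$ depending only on $\delta$.

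Thus $N_\lambda-N_\lambda^\circ\le M_D$ on an overwhelming event, where $D=K\cap\{h\le\delta\}$. Apply Lemmas 2.2 and 2.3, letting $\delta\to0$ and then $\varepsilon\to0$. The claim follows from (1.1). ∎

The next step shrinks the arc until it meets a point. Marckert [15] used this device with circular arcs to compute probabilities of convex position. With parabolic arcs, all the resulting pieces are affinely equivalent, which gives a closed equation in one variable.

**Lemma 6.2.** *We have $\varphi(0)=1$ and*
$$\varphi'(\lambda)+\varphi(\lambda)=6z\int_0^1u(1-u)\,\varphi(\lambda u^3)\,\varphi(\lambda(1-u)^3)\,du.\tag{6.1}$$

*Proof.* Use the coordinates $(u,\rho)$ defined by $h=6\rho u(1-u)$. Lebesgue measure becomes $6u(1-u)\,du\,d\rho$. So the point with the largest $\rho$ has density $6u(1-u)e^{-(\lambda-\rho)}$.

Given this point, the others form a Poisson process in $S_\rho$. The point is a vertex, because it lies on the arc of $S_\rho$. Removing from $S_\rho$ the triangle spanned by this point and the corners leaves two parabolic segments, of areas $\rho u^3$ and $\rho(1-u)^3$. The remaining vertices are exactly those of the two independent problems in these segments. Hence
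$$\varphi(\lambda)=e^{-\lambda}+6z\int_0^\lambda e^{-(\lambda-\rho)}\int_0^1u(1-u)\varphi(\rho u^3)\varphi(\rho(1-u)^3)\,du\,d\rho.$$
Differentiate in $\lambda$. ∎

*Proof of Theorem 6.1.* Put $F(x):=\varphi(x^3/3)$ and $\gamma:=4^{1/3}G(s)$. By Lemma 6.1, $F(x)=e^{\gamma x+o(x)}$. Equation (6.1) becomes
$$xF'(x)+x^3F(x)=6z\int_0^x\eta F(\eta)\,(x-\eta)F(x-\eta)\,d\eta.\tag{6.2}$$

*The Laplace transform.* Define
$$U(y):=2z\int_0^\infty xF(x)e^{xy}\,dx.$$
The integral converges for $\operatorname{Re}y<-\gamma$ and diverges for real $y>-\gamma$. By Landau's theorem [22, Theorem II.5b], the Laplace transform of a nonnegative function is singular at its abscissa of convergence. So $U$ is singular at $-\gamma$.

Multiply (6.2) by $2zxe^{xy}$ and integrate over $x>0$. The three terms give $-2U-yU'$, $U'''$ and $6UU'$, respectively. Thus
$$U'''=6UU'+yU'+2U,\qquad y<-\gamma.\tag{6.3}$$
Since $F(0)=1$, as $y\to-\infty$ we have
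$$U\sim2zy^{-2},\qquad U'=O(|y|^{-3}),\qquad U''=O(y^{-4}).\tag{6.4}$$

*Reduction to Painlevé II.* Equation (6.3) is the self-similar reduction of the Korteweg–de Vries equation, whose link with Painlevé II is classical [11]. We give the computation in order to identify the parameter and the solution.

Put $W:=2U+y$. Then (6.3) reads $W'''=3WW'-2yW'-W$. It follows by differentiation that the left side of
$$2WW''-W'^2-2W^2(W-y)=-\beta^2,\qquad\beta:=\sqrt{1+8z}=2\alpha+1,\tag{6.5}$$
is constant. Its value is found from (6.4) by letting $y\to-\infty$.

Define
$$q:=\frac{W'-\beta}{2W}.$$
On $(-\infty,-\gamma)$ we have $W'=1+2U'>0$. At a real zero of $W$, (6.5) therefore forces $W'=\beta$. So $q$ is analytic on the whole interval.

By (6.5),
$$q'+q^2=\frac{2WW''-W'^2+\beta^2}{4W^2}=U.$$
The definition of $q$ can be written as $U'=2qU+yq+\alpha$. Substituting $U=q'+q^2$ gives $q''=2q^3+yq+\alpha$. By (6.4), $q\sim-\alpha/y$, so $q$ solves (1.2).

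If the meromorphic function $q$ were regular at $-\gamma$, then $U=q'+q^2$ would be regular there too. Hence $-\gamma$ is the smallest real pole of $q$. This proves the formula for $G$.

*Uniqueness.* The difference $\Delta$ of two solutions of (1.2) satisfies $\Delta''=(y+O(y^{-2}))\Delta$. Write
$$(\Delta,\Delta')=a_1(\mathrm{Ai},\mathrm{Ai}')+a_2(\mathrm{Bi},\mathrm{Bi}').$$
The Airy functions are $O(|y|^{-1/4})$ at $-\infty$, so $a=(a_1,a_2)$ satisfies $|a'|\le C|y|^{-5/2}|a|$. Unless $\Delta\equiv0$, the vector $a$ therefore has a nonzero limit at $-\infty$. The oscillatory asymptotics of the Airy functions then give $\limsup|y|^{1/4}|\Delta|>0$. This contradicts $\Delta=O(1/|y|)$.

*Analyticity.* Let $z$ range over a small complex neighborhood of some $z_0>0$. At a fixed, sufficiently negative $y$, the values $q(y)$ and $q'(y)$ are analytic in $z$, and so is $\alpha$. Continue the solution along the real axis and around a small circle centered at the pole belonging to $z_0$. On this circle $U$ is analytic in $z$, by analytic dependence of solutions on their data.

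Every pole $y_0$ of $U=q'+q^2$ has principal part $2(y-y_0)^{-2}$. So $\frac1{4\pi i}\oint yU\,dy$ counts the poles inside the circle, and $\frac1{8\pi i}\oint y^2U\,dy$ is their sum. For $z$ near $z_0$ there is thus one such pole, and it is analytic in $z$. For real $z$ it equals $-\gamma$, because $G$ is continuous. ∎

**Remark.** For $z=j(j+1)/2$, the proof gives $U=\sum2(y-y_k)^{-2}$, summed over the roots $y_k$ of $Q_j$. Inverting the transform yields, for every $\lambda$,
$$\mathbb E z^{N^\circ_\lambda}=\frac1z\sum_ke^{-y_k(3\lambda)^{1/3}}.$$
For instance, $\mathbb E\,3^{N_\lambda^\circ}=\sum_{k\ge0}(12\lambda)^k/(3k)!$.

## 7. Upper tails for the $k$-face functionals

When $d\ge4$, a small cluster of vertices can carry a positive proportion of all faces. A comparable localization governs the edge count of random geometric graphs [8].

**Theorem 7.1.** *Let $K$ be the unit ball, $d\ge4$, $1\le k\le d-1$ and $\nu:=\min(k+1,\lfloor d/2\rfloor)$. For each $\varepsilon>0$ there are $c,C>0$ such that, for large $\lambda$,*
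$$\exp(-C\lambda^{\tau/\nu}\log\lambda)\le P\big[f_k(K_\lambda)\ge\mathbb Ef_k(K_\lambda)+\varepsilon\lambda^\tau\big]\le\exp(-c\lambda^{\tau/\nu}\log\lambda).$$

*Proof.* Put $L:=\lambda^\tau$. Note that $\nu\ge2$ and that $\mathbb Ef_k(K_\lambda)=O(L)$ [6].

*Lower bound.* Rescale parabolically at a boundary point, so that the intensity is constant. We can arrange that the ball lies in $\{h\ge|v|^2-d-1\}$ and exhausts the interior of this set as $\lambda\to\infty$. That interior contains the moment curve $(u,u^2,\dots,u^d)$, $0\le u\le1$. Mark on the curve the $M$ nodes $u=i/M$, $1\le i\le M$.

Choose $\lfloor d/2\rfloor$ disjoint pairs of adjacent nodes avoiding the first node, and add the first node if $d$ is odd. The monic polynomial with these $d$ roots has bounded coefficients and is at least $M^{-d}$ at all other nodes. It defines a hyperplane through the chosen nodes, with the others above it. The relevant Vandermonde determinants are at least $M^{-d^2}$, so this persists when each node moves by at most $M^{-C}$. The caps below all these hyperplanes lie in a fixed bounded set $D$, which we take to contain a neighborhood of the curve.

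With probability at least $M^{-CM}$, the process in $D$ consists of exactly one point that close to each node. All the chosen $d$-sets are then facets of $K_\lambda$. At least $cM^\nu$ sets of $\nu$ nodes lie in such a facet, and hence in a $k$-face. So $f_k(K_\lambda)\ge cM^\nu$. Take $M$ to be a large multiple of $L^{1/\nu}$.

*Upper bound.* The *level* of a $k$-face is the least $j\ge0$ such that some hyperplane exposing it cuts off an empty cap of volume at most $2^j/\lambda$. Let $j_1$ be the largest integer with $2^{j_1}\le L^{1/\nu}\log^2L$. Faces of level above $j_1$ occur with probability at most $CL\exp(-c2^{j_1})$, and we may ignore them.

For $j\le j_1+C$, a net on the sphere gives a family $\mathcal C_j$ of at most $CL$ caps of volume at most $C2^j/\lambda$, with two properties:

- The family splits into $C$ classes of disjoint caps.
- For each $x$, all caps of volume at most $2^j/\lambda$ containing $x$ lie in one member $D_j(x)$.

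Assign a face of level $j$ to $D_j(x)$, where $x$ is its lexicographically first vertex. The number $Y_D$ of faces assigned to $D\in\mathcal C_j$ depends only on $\mathcal P_\lambda\cap D$.

By the upper bound theorem [16], a polytope in $\mathbb R^d$ with $M$ vertices has at most $CM^\nu$ faces of dimension $k$. So $Y_D\le CM_D^\nu$. Also $P[Y_D>0]\le Ce^{-c2^j}$, because for $j\ge1$ one of $C$ fixed caps of volume $c2^j/\lambda$ must be empty.

If $M\ge C2^{j(1+\tau)/2}$, Lemma 2.2 gives $P[M_D\ge M]\le M^{-cM}$. Otherwise $M\log M\le C2^j$. Together these bounds give
$$P[Y_D\ge y]\le C\exp\big(-c2^j-cy^{1/\nu}\log y\big),\qquad y\ge1.\tag{7.1}$$

Fix large constants $j_0$ and $y_0$. Call a term $Y_D$ *small* if $j\le j_0$ and $Y_D\le y_0$, *large* if $Y_D>L/\log^{10}L$, and *medium* otherwise.

The sum of the small terms has mean at most $\mathbb Ef_k(K_\lambda)$. By Hoeffding's inequality in each class, it exceeds its mean by $\varepsilon L/3$ with probability at most $Ce^{-cL}$.

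For the medium terms put $\theta:=L^{1/\nu-1}\log^4L$, so that $\theta Y_D\le Y_D^{1/\nu}$. Given $\eta>0$, (7.1) lets us choose $j_0$ and $y_0$ so that
$$\mathbb E\exp\big(\theta Y_D\mathbf 1\{\text{medium}\}\big)\le1+\theta\eta2^{-j}.$$
Apply (2.2) with $H\le C\log L$ classes and $\eta$ small. The medium terms then sum to more than $\varepsilon L/3$ with probability at most $\exp(-cL^{1/\nu}\log^3L)$.

Finally, each cap with a large term lies in some $D\in\mathcal C_{j_1+C}$ with $M_D\ge M_1:=c(L/\log^{10}L)^{1/\nu}$. By the upper bound theorem, the large terms sum to at most $CT^\nu$, where
$$T:=\sum_{D\in\mathcal C_{j_1+C}}M_D\mathbf 1\{M_D\ge M_1\}.$$
Since $\tau<1$, Lemma 2.2 gives $P[M_D\ge M]\le L^{-cM}$ for $M\ge M_1$. By (2.2), $\mathbb E L^{c'T}\le C$ for some $c'>0$. Hence
$$P[CT^\nu\ge\varepsilon L/3]\le C\exp(-cL^{1/\nu}\log L).$$
Adding the three bounds completes the proof. ∎
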